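# The dynamical roughening transition of the sine-Gordon model at weak coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-scale behaviour of the massless dynamical sine-Gordon model on the square lattice, at fixed small coupling, on both sides of the Kosterlitz–Thouless point $\beta_c^2\approx8\pi$ and at that point. For $\beta\ge\beta_c$, the mobility is close to one, the spectral gap in a square of side $N$ is of order $N^{-2}$, and the rescaled stationary solution converges to a linear stochastic heat equation with renormalized coefficients. For $\beta<\beta_c$, the mobility vanishes. The proof rests on a sum rule which makes the running coupling square-summable, and on dynamical estimates which need only this property.

## 1. Introduction

The two-dimensional dynamical sine-Gordon equation is by now well understood in the subcritical regime $\beta^2<8\pi$. Local solutions were constructed in [HS16, CHS18]. Global bounds were obtained by Bringmann and Cao [BC24] for $\beta^2<6\pi$, and by Esquivel and Schwarzfischer [ES26] for $\beta^2<8\pi$. Log-Sobolev inequalities for the massive model were proved in the same two ranges in [BB21] and [Rad26].

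All of these results stop at $8\pi$, and no non-trivial limit is expected beyond it [HS16, Section 1]. However, Chui and Weeks [CW78] proposed the equation in order to describe what happens at this threshold. They interpret the solution as the height of a crystal surface, and the threshold as its roughening transition. The renormalization group analyses in [CW78, NG87] predict that a rough surface relaxes diffusively, and that its mobility drops discontinuously to zero at the transition. We prove this at weak coupling.

Let $N=4^J$, $\Lambda=\{1,\dots,N\}^2$, and $\langle u,Au\rangle=\sum_{x\sim y}(u_x-u_y)^2$, where the sum is over the edges of $\Lambda$. For $z,\beta>0$ and independent Brownian motions $B_x$, consider
$$
du_x=-\big((Au)_x+z\beta\sin(\beta u_x)\big)\,dt+\sqrt2\,dB_x .\tag{SG}
$$
The subcritical theory corresponds to $z\asymp N^{\beta^2/4\pi-2}\to0$. Here we keep $z$ fixed. Put $p=2\pi/\beta$. On $\mathbb R^\Lambda/p\mathbb Z\mathbf 1$, the dynamics is reversible for the probability measure
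$$
\nu\propto e^{-H},\qquad H(u)=\tfrac12\langle u,Au\rangle-z\sum_x\cos(\beta u_x).
$$
We always start it from $\nu$, and denote its spectral gap by $\operatorname{gap}_N$.

The *mobility* is the normalized diffusion constant of the mean height $\bar u=N^{-2}\sum_xu_x$:
$$
\mu_N=\lim_{t\to\infty}\frac{N^2}{2t}\,\mathbb E\big[(\bar u(t)-\bar u(0))^2\big].
$$
By the Einstein relation, it is also the linear response of the growth velocity to a constant force.

The static phase is detected by the inverse stiffness. Let $q_L,q_R$ be the uniform probability vectors on the leftmost and rightmost columns of $\Lambda$, and set
$$
\sigma_N=\operatorname{Var}_\nu\langle q_R-q_L,u\rangle+N^{-1},\qquad \sigma=\lim_{N\to\infty}\sigma_N .
$$
We will see that the limit exists. For $z=0$, one has $\mu_N=\sigma_N=1$.

Finally, for a function $h$ on $[0,1]^2$, let $h_N(x)=h\big((x-(\frac12,\frac12))/N\big)$. For $m\in\mathbb N_0^2$, let $g^m(x)=\cos(\pi m_1x_1)\cos(\pi m_2x_2)$ and
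$$
Y^N_t(m)=N^{-2}\langle g^m_N,u(N^2t)\rangle .
$$
For $m=0$, we subtract the value at time zero.

**Theorem 1.1 (Dynamical roughening transition).** *Let $\beta_*\ge6$ and $0<\varepsilon<\frac12$. There is $z_*>0$ such that, for each $0<z\le z_*$, there is $\beta_c=\beta_c(z)$ with $8\pi<\beta_c^2\le8\pi+\varepsilon$ and the following properties.*

1. *If $0<\beta<\beta_c$, then $\sigma=0$, $\mu_N\to0$, and $Y^N_t(m)\to0$ in probability for $m\ne0$.*
2. *If $\beta_c\le\beta\le\beta_*$, then $\mu_N$ converges to a limit $\mu$, and*
$$
1-\varepsilon\le\mu\le\sigma<1,\qquad cN^{-2}\le\operatorname{gap}_N\le CN^{-2},
$$
*where $c,C>0$ depend only on $\beta_*$. Moreover, the finite-dimensional distributions of $Y^N$ converge to those of the solution of*
$$
\partial_tY=\frac\mu\sigma\Delta Y+\sqrt{2\mu}\,\xi\tag{1.1}
$$
*on $[0,1]^2$ with Neumann boundary conditions. Here $\xi$ is space-time white noise, the non-zero modes are stationary, and the zero mode starts from zero.*

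**Remark 1.2.**

1. The static rough phase has been studied extensively, see [FS81, MK91, DH00, BPR24]. Falco [Fal12] constructed the Kosterlitz–Thouless line at small activity. The preprint [OAI26] obtains Gaussian limits for the discrete Gaussian model up to and including its threshold. The closest dynamical result known to us is [BB20], which determines the spectral gap of *hierarchical* models in the rough phase. For uniformly convex gradient models, the analogue of (1.1) is due to [GOS01].
2. The endpoint $\beta=\beta_c$ is the most delicate case, and it is what makes the mobility jump. There, the effective coupling at scale $L$ is expected to decay only like $1/\log L$. An estimate which loses one power of it at each scale gives neither $\mu>0$ nor the sharp gap.
3. The theorem is restricted to small $z$, to equilibrium, and to side lengths $4^J$. We prove the Nelson–Kosterlitz inequality $\beta_c^2\sigma(\beta_c)\ge8\pi$, but not the equality predicted in [NK77].

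Our starting point is the idea of [BC24] to absorb a large deterministic field into a phase $e^{i\beta\theta}$ and to prove estimates which are uniform in $\theta$. We do this at every step of a block-spin transformation in the style of [GK80], which removes the large-field problem. As in [Rad26], we split each effective potential into its average over constant shifts and an oscillating part, and we propagate a weighted bound on the Hessian.

Let $z_j$ be the size of the oscillating part at scale $4^j$. At $\beta_c$ there is no contraction for $z_j$. Instead, we compare $z_j$ with the expectation of a charged observable in a small square. A correlation inequality shows that each time such squares are glued together, $\sigma_N$ drops by the square of this expectation. This yields $\sum_jz_j^2\lesssim z^2+1-\sigma$. We then transport vector fields from coarse to fine scales. The first-order errors in their norms decay geometrically, so only $\sum_j z_j^2$ enters.

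Section 2 contains the setup, the main propositions, and the proof of Theorem 1.1. The four propositions are proved in Sections 3–6.

## 2. Setup and main propositions

A function is *periodic* if it is invariant under $u\mapsto u+p\mathbf 1$. We write $\partial_{\mathbf 1}$ for the derivative in the direction $\mathbf 1$. A *charge* is a vector $q$ with $\langle q,\mathbf 1\rangle\in\beta\mathbb Z$, and it is *neutral* if $\langle q,\mathbf 1\rangle=0$. We put
$$
\hat\nu(q)=\nu(\cos\langle q,u\rangle),\qquad\zeta_n(N)=\hat\nu(n\beta q_R),\qquad\chi=q_R-q_L,\qquad\ell(x)=x_1/N,
$$
so that $A\ell=\chi$.

Let $\mathcal L$ be the generator of (SG), and let $G_*$ be the centred periodic function with $\mathcal L(\sum_xu_x-G_*)=0$. It exists because $\nu$ is a bounded perturbation of the product of a Gaussian measure and the uniform measure on a circle. Since $\sum_x u_x-G_*$ is a martingale,
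$$
\mu_N=N^{-2}\nu|\mathbf 1-\nabla G_*|^2=N^{-2}\inf_{G\text{ periodic}}\nu|\mathbf 1-\nabla G|^2.\tag{2.1}
$$

### 2.1. Correlation inequalities

Let $M$ be a positive definite matrix and let $z_x\ge0$. Denote by $\nu_M$ the measure obtained from $\nu$ by replacing $A$ with $M$ and $z$ with $(z_x)$. Let $Z_M(\theta)$ be the expectation of $\exp\sum_xz_x\cos\beta(u_x+\theta_x)$ under the Gaussian measure with covariance $M^{-1}$.

The next lemma is proved by Ginibre's duplication [Gin70]. For Gaussian measures on lattices, (a) and (c) are due to Regev and Stephens-Davidowitz [RS17].

**Lemma 2.1.**

* **(a)** *One has $\hat\nu_M>0$ and $\hat\nu_M(q+q')\hat\nu_M(q-q')\ge\hat\nu_M(q)^2\hat\nu_M(q')^2$. The function $\log\hat\nu_M(q)+\frac12\operatorname{Var}\langle q,u\rangle$ is convex and non-negative.*
* **(b)** *$\hat\nu_M(q)$ is non-decreasing in $M$ and in each $z_x$.*
* **(c)** *Inserting phases into the cosines, or adding a linear term to the Hamiltonian, can only increase the covariance matrix.*
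* **(d)** *The ratio $Z_M(\theta)/Z_M(0)=e^{-\langle\theta,M\theta\rangle/2}\nu_M(e^{\langle M\theta,u\rangle})$ is at most one and non-increasing in $M$. Hence $\Pi_M(\theta)=\langle\theta,M\theta\rangle-\operatorname{Var}\langle M\theta,u\rangle$ is non-negative and non-decreasing in $M$.*

*Proof.* For independent Gaussian fields $u,u'$, the fields $a=(u+u')/2$ and $b=(u-u')/2$ are independent and have the same law. The product of the two interaction weights is $\exp(2\sum_xz_x\cos\beta a_x\cos\beta b_x)$. This kernel is positive semidefinite and even in each variable.

Up to normalization, $\hat\nu_M(q)\hat\nu_M(q')$ is the pairing of $\cos\langle q+q',a\rangle$ with $\cos\langle q-q',b\rangle$ against this kernel. Cauchy–Schwarz gives the inequality in (a). Likewise, $Z_M(\theta)Z_M(\theta')$ is a positive semidefinite kernel evaluated at $(\theta\pm\theta')/2$, so
$$
Z_M(\theta+\theta')Z_M(\theta-\theta')Z_M(0)^2\ge Z_M(\theta)^2Z_M(\theta')^2.\tag{2.2}
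$$
Expanding to second order in $q'$ gives the convexity in (a). Expanding in $\theta'$ gives (c), since a linear term can be absorbed into the phases and the covariance is $M^{-1}+M^{-1}\operatorname{Hess}\log Z_M(\theta)M^{-1}$. The bounds $\hat\nu_M>0$ and $Z_M\le Z_M(0)$ hold because $e^{z\cos}$ has non-negative Fourier coefficients.

By (a), $\operatorname{Cov}(\cos\langle q,u\rangle,\cos\langle q',u\rangle)\ge0$. This and its limit $q'\to0$ give (b). If $M\le M'$, then $Z_M(\theta)=\mathbb EZ_{M'}(\theta+\theta')$ for a centred Gaussian $\theta'$. Symmetrizing in $\theta'$ and using (2.2) gives (d). ∎

We also use the lemma when the kernel of $M$ is spanned by indicators of disjoint sets. This case follows by replacing $M$ with $M+t$ and letting $t\downarrow0$. The constant mode of each set is then taken modulo $p$, and charges must have total in $\beta\mathbb Z$ on each set. We refer to the upper bound in (d) as *Gaussian domination*.

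### 2.2. Effective potentials

For $1\le j\le J$, divide $\Lambda$ into blocks of side $4^j$. A field at level $j$ has two components in each block. Distances between its indices are measured in the sup norm, in units of blocks. The operator $Q_j$ maps $u$ to its averages over each block (first component) and over the rightmost column of each block (second component). Level $0$ is $\Lambda$ itself.

There is an averaging operator $Q$ with $Q_{j+1}=QQ_j$. It averages the first component over $16$ sub-blocks and the second over the $4$ rightmost ones. Define
$$
\phi_0=u,\qquad\phi_{j+1}=Q\phi_j+\text{an independent standard Gaussian vector}.
$$
For $j\ge1$, the noise $\phi_j-Q_ju$ has a diagonal covariance $s_j$ with entries in $[1,\frac43]$.

For a periodic function $F$ at level $j$, set
$$
\bar F(\phi)=\frac1p\int_0^pF(\phi+s\mathbf 1)\,ds,\qquad\mathcal RF(\psi)=-\log\int e^{-F(\phi)-|\psi-Q\phi|^2/2}\,d\phi .
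$$
Given phases $\theta\in\mathbb R^\Lambda$, define the periodic functions $F_j=F_j^\theta$ by
$$
F_0(u)=\tfrac12\langle u,Au\rangle-z\sum_x\cos\beta(u_x+\theta_x),\qquad F_{j+1}=\mathcal RF_j-\big\langle\nabla\overline{\mathcal RF_j}(0),\,\cdot\,\big\rangle .
$$
For $\theta=0$, the linear terms vanish by symmetry, and $e^{-F_j}$ is proportional to the density of $\phi_j$. For $z=0$, we have $F_j=\frac12\langle\phi,A_j\phi\rangle$ up to a constant, where $A_0=A$ and
$$
\langle\phi,A_j\phi\rangle=\min_u\big(\langle u,Au\rangle+|s_j^{-1/2}(\phi-Q_ju)|^2\big).\tag{2.3}
$$

**Lemma 2.2.** *For all $\theta,j,\psi$, there is $\theta'$ such that $F_j^\theta(\psi+\cdot)-F_j^{\theta'}$ is affine. Furthermore, $\operatorname{Hess}F^\theta_j(\psi)\le\operatorname{Hess}F_j^0(0)$.*

*Proof.* Both claims are clear for $j=0$. Suppose the first holds at level $j$, and let $\psi$ be a field at level $j+1$. Let $\phi_*$ minimize the coercive function $\bar F_j^\theta(\phi)+\frac12|\psi-Q\phi|^2$, and put $r=\psi-Q\phi_*$. Then $\nabla\bar F^\theta_j(\phi_*)=Q^*r$. By induction and the normalization $\nabla\bar F_j^{\theta'}(0)=0$,
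$$
F_j^\theta(\phi_*+h)+\tfrac12|\psi+g-Q(\phi_*+h)|^2=F_j^{\theta'}(h)+\tfrac12|g-Qh|^2+\langle r,g\rangle+\text{const}.
$$
Integrating over $h$ proves the first claim.

Up to an affine function of $\psi$, we have $F_j(\psi)=-\log\int e^{-F_0(u)+\langle h,u\rangle-|s_j^{-1/2}(\psi-Q_ju)|^2/2}du$ for some $h$. Its Hessian is $s_j^{-1}-s_j^{-1}Q_j\operatorname{Cov}(u)Q_j^*s_j^{-1}$, so Lemma 2.1(c) gives the second claim. ∎

We measure the oscillating part by
$$
S_j=\partial_{\mathbf 1}F_j,\qquad z_j=\sup|\partial_xS_j(\phi)|,\qquad\tilde z_j=\sum_{i\le j}2^{i-j}z_i .
$$
The supremum is over all $J\ge j$, $\theta$, $\phi$ and $x$. In particular, $z_0=z\beta^2$. For a constant $\gamma>0$ fixed in Section 4 and a parameter $\eta>0$, consider the condition
$$
|\partial_x\partial_yF_j(\phi)-A_j(x,y)|\le\eta\,e^{-2\gamma|x-y|}\quad\text{for all }J\ge j,\ \theta,\ \phi,\ x,\ y.\tag{$\mathrm H_j$}
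$$
We call $(\beta,z)$ *$\eta$-regular* if $(\mathrm H_j)$ and $\operatorname{Hess}\bar F_j\ge\frac12A_j$ hold for all $j$, and $\sum_jz_j^2\le\eta^2$.

### 2.3. Main results

The first proposition needs no smallness assumption.

**Proposition 2.3 (Sum rule).** *Let $z,\beta>0$.*

1. *For $n\ge1$ and $N\ge1$, one has $\sigma_N-\sigma_{4N}\ge c_n\sigma_N^2\zeta_n(N)^2$. The constant $c_n>0$ depends only on $n$ and, locally uniformly, on $\beta$.*
2. *Either $\sigma=0$ or $\beta^2\sigma\ge8\pi$.*
3. *For neutral $q$, one has $\operatorname{Var}\langle q,u\rangle\ge\mu_N\langle q,\ell\rangle^2$. In particular, $\limsup_N\mu_N\le\sigma$.*
4. *For smooth $h$, one has $\limsup_N\log\nu(e^{\langle Ah_N,u\rangle})\le\frac\sigma2\int|\nabla h|^2$.*

In the next three propositions and in Sections 4–6, we assume $8\pi\le\beta^2\le\beta_*^2$. Implicit constants depend only on $\beta_*$, unless indicated.

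**Proposition 2.4 (Effective potentials).** *For every $\eta>0$, there is $\delta>0$ such that $(\beta,z)$ is $\eta$-regular whenever $z\le\delta$ and $\sigma\ge1-\delta$. For every $\kappa>0$, it is also $\eta$-regular whenever $\beta^2\ge8\pi+\kappa$ and $z$ is sufficiently small depending on $\eta$ and $\kappa$.*

**Proposition 2.5 (Mobility and gap).** *If $\eta$ is sufficiently small and $(\beta,z)$ is $\eta$-regular, then $\mu_N\ge1-C\eta$ and $\operatorname{gap}_N\asymp N^{-2}$.*

**Proposition 2.6 (Scaling limit).** *Under the same assumptions, $\mu_N$ converges to a limit $\mu$, and $Y^N$ converges to the solution of (1.1) as in Theorem 1.1.*

*Proof of Theorem 1.1.* Choose $\eta$ small with $C\eta\le\varepsilon$, and let $\delta$ be given by Proposition 2.4. Choose $\kappa\le\varepsilon$ with $8\pi/(8\pi+\kappa)\ge1-\delta$. Then choose $z_*\le\delta$ so that the second part of Proposition 2.4 applies.

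If $\beta^2\ge8\pi+\kappa$, then $(\beta,z)$ is $\eta$-regular, and $\sigma>0$ by Propositions 2.5 and 2.3(3). If $\beta^2<8\pi+\kappa$ and $\sigma>0$, then $1\ge\sigma\ge8\pi/\beta^2\ge1-\delta$ by Proposition 2.3(2). Thus $(\beta,z)$ is $\eta$-regular whenever $\sigma>0$.

Applying Lemma 2.1(b) to the field $\beta u$ shows that the continuous function $\beta\mapsto\beta^2\sigma_N$ is non-decreasing. Therefore
$$
\{\beta\le\beta_*:\sigma>0\}=\bigcap_N\{\beta\le\beta_*:\beta^2\sigma_N\ge8\pi\}
$$
is a closed interval $[\beta_c,\beta_*]$ with $\beta_c^2\le8\pi+\kappa$. Proposition 2.3(1) gives $\sigma<\sigma_1=1$, so $\beta_c^2>8\pi$. Part 1 now follows from Proposition 2.3(3)–(4). Part 2 follows from Propositions 2.3(3), 2.5 and 2.6. ∎

## 3. The sum rule

In this section, we prove Proposition 2.3. Cut a square of side $KN$ into $K^2$ cells of side $N$. For an interface $e$ between two cells, let $J_e(u)$ be the difference of the averages of $u$ on its two sides. Given a set $E$ of interfaces and $\lambda\le N$, let
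$$
\langle u,Mu\rangle=\sum_{\text{cells }i}\langle u,A^{(i)}u\rangle+\lambda\sum_{e\in E}J_e(u)^2,
$$
where $A^{(i)}$ is the operator $A$ of cell $i$. By Cauchy–Schwarz, $M\le A$.

A *flux* is a vector $y\in\mathbb R^E$, with interfaces crossed rightwards or upwards. Let $\partial_iy$ be the sum, over the faces of cell $i$, of the outgoing flux times the uniform probability vector on that face. Writing each $e^{-\lambda J_e^2/2}$ as a Fourier integral, we obtain
$$
\hat\nu_M(q)=\frac{\int\mathcal W(q,y)\,dy}{\int\mathcal W(0,y)\,dy},\qquad\mathcal W(q,y)=e^{-|y|^2/2\lambda}\prod_i\hat\nu(q|_i+\partial_iy).\tag{3.1}
$$
Here $\hat\nu$ refers to a single cell. Integration over the constant modes restricts $y$ to the fluxes for which each $q|_i+\partial_iy$ is a charge. These form a union of translates of the space of divergence-free fluxes, and $dy$ is the same Lebesgue measure on each translate.

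Put $V=\operatorname{Var}\langle\chi,u\rangle=\sigma_N-1/N$. By Lemma 2.1(a) and Gaussian domination, a neutral combination of faces with bounded coefficients has $\hat\nu\gtrsim1$, uniformly in $N$.

*Proof of part 1.* Take $K=4$ and $\lambda=1$, and keep $\ell=x_1/N$. Let $h_e=1$ if $e$ separates horizontally adjacent cells, and $h_e=0$ otherwise. After a shift of $y$, formula (3.1) reads
$$
\hat\nu_M(\alpha M\ell)\propto\int e^{-|y+\alpha h/N|^2/2}\prod_i\hat\nu(\partial_iy+\alpha\chi)\,dy .
$$
Let $T(y)$ be the logarithmic derivative of the integrand at $\alpha=0$. Put $D_i(y)=V+\partial_\alpha^2\log\hat\nu(\partial_iy+\alpha\chi)|_{\alpha=0}$, which is non-negative by Lemma 2.1(a). Let $\mathbf E$ be the expectation over $y$ with weight $\mathcal W(0,y)$, whose total mass is $O(1)$. Differentiating twice gives
$$
\Pi_M(\ell)=16(1-\sigma_N)+\mathbf E\Big[T^2+\sum_iD_i\Big].
$$
Since $\Pi_M(\ell)\le\Pi_A(\ell)=16(1-\sigma_{4N})$, it suffices to bound the last expectation from below.

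Let $g(a)=\log\hat\nu(n\beta q_R+a\chi)$, $D=g''+V\ge0$, and $I=\int_{-n\beta/2}^0D$. By reflection symmetry, $g$ is even about $-n\beta/2$. Hence $g'(0)=I-Vn\beta/2$.

First let $E$ be a single interface with $h_e=1$. The flux $y=n\beta$ has probability $\gtrsim\zeta_n^2$, and
$$
T(n\beta)=2g'(0)-n\beta/N=2I-n\beta\sigma_N .
$$
This proves the claim unless $\frac14n\beta\sigma_N\le I\le\frac34n\beta\sigma_N$.

In the remaining case, $g'$ is bounded on $[-n\beta/2,0]$, so $e^g\gtrsim\zeta_n$ there. Let $E$ be the cycle through all eight cells of a rectangle with four columns and two rows. Consider a circulation $a$ which runs rightwards in the upper row, plus an extra flux $n\beta$ through the middle interface of that row. The two cells next to this interface each have weight $e^{g(a)}$ and $D_i=D(a)$. The other six cells are neutral. Thus
$$
\mathbf E\sum_iD_i\gtrsim\int_{-n\beta/2}^0e^{2g}D\gtrsim\sigma_N\zeta_n^2,
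$$
which suffices because $\sigma_N\le1$. ∎

*Proof of part 2.* This is the energy–entropy argument of [KT73]. Suppose that $0<\beta^2\sigma<8\pi$. By part 1, $\zeta_n(N)\to0$ for every $n$. Fix $\lambda$ with $b:=\beta^2(\sigma+2/\lambda)/4\pi<2$. Let $E$ contain all interfaces, and let $q$ be $\beta$ times the uniform probability vector on the rightmost column of the large square.

Let $i$ be a cell at distance at least $K/4$ from the boundary. There is a flux $t^i$ for which cell $i$ carries the charge $\beta q_R$, every other cell is neutral, and
$$
|t^i|^2\le\frac{\beta^2}{2\pi}\log K+C,\qquad\sum_{\text{cells}}(t^i_R-t^i_L)^2\le C .
$$
Here $t_L,t_R$ are the fluxes through the left and right faces, and $q$ counts as a flux $\beta/K$ through each outer right face. To construct $t^i$, solve $\Delta f=\beta\delta_i$ in $[0,K]^2$, with normal derivative $\beta/K$ on the right side and $0$ on the other sides. Integrate $\nabla f$ over the interfaces, and modify the result on the $3\times3$ cells around $i$.

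The charge of a neutral cell is the sum of a horizontal dipole $\frac12(t_L+t_R)\chi$, a vertical dipole, and a quadrupole with coefficient $\frac12(t_R-t_L)$. These are uncorrelated by reflection symmetry. The variances of all neutral cells therefore sum to at most $V|t^i|^2+C$. For large $N$, Lemma 2.1(a) gives $\mathcal W(q,t^i)\ge cK^{-b}\zeta_1(N)$.

For divergence-free $y$, Lemma 2.1(a) also gives
$$
\tfrac12\big(\mathcal W(q,t^i+y)+\mathcal W(q,t^i-y)\big)\ge\mathcal W(q,t^i)\mathcal W(0,y).
$$
Different cells $i$ give different translates in (3.1). Summing over $i$, we find
$$
\zeta_1(KN)\ge\hat\nu_M(q)\ge cK^{2-b}\zeta_1(N)\,\frac{\int_{\operatorname{div}y=0}\mathcal W(0,y)\,dy}{\int\mathcal W(0,y)\,dy}.
$$
Fix $K$ with $cK^{2-b}\ge4$. If a fixed combination $q'$ of faces has total charge $n\beta>0$, then Lemma 2.1(a) gives $\hat\nu(q')^2\hat\nu(q'-n\beta q_R)^2\le\zeta_n(N)$, so $\hat\nu(q')\to0$. By dominated convergence, the last fraction tends to one. Hence $\zeta_1(KN)\ge2\zeta_1(N)>0$ for all large $N$, which is impossible. ∎

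*Proof of part 3.* Let $w=(\mathbf 1-\nabla G_*)/\mu_N$. Then $\nu\langle w,\nabla G\rangle=0$ for periodic $G$, and $\nu\langle w,\mathbf 1\rangle=N^2$. Taking $G=u_x-u_y$ shows that $\nu(w_x)=1$ for all $x$. Differentiating the equation for $G_*$ gives $(-\mathcal L+\operatorname{Hess}H)w=0$. Since $\operatorname{Hess}H$ is bounded, Bochner's formula gives $\nabla w\in L^2(\nu)$.

Let $v_x=\ell(x)w_x$ and $\Phi=\langle v,\nabla H\rangle-\operatorname{div}v$. Integration by parts yields $\nu(\langle q,u\rangle\Phi)=\langle q,\ell\rangle$ and
$$
\nu(\Phi^2)\le\nu\langle v,(-\mathcal L+\operatorname{Hess}H)v\rangle=\sum_{x\sim y}\nu(w_xw_y)(\ell(x)-\ell(y))^2\le N^{-2}\nu|w|^2=\mu_N^{-1}.
$$
Cauchy–Schwarz proves the inequality, and $q=\chi$ gives the last assertion. ∎

*Proof of part 4.* Cut $\Lambda$ into independent cells of a fixed side $L$. By Lemma 2.1(d), $Z_A(h_N)/Z_A(0)$ is at most the product of the corresponding ratios for the cells. Each of these is smooth, even, and invariant under constant shifts. By Taylor expansion and the symmetries of a square, its logarithm is
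$$
-\tfrac12(1-\sigma_L)L^2N^{-2}|\nabla h|^2+O_L(N^{-3}).
$$
Sum over the cells, let $N\to\infty$, and then let $L\to\infty$. ∎

## 4. Estimates for the effective potentials

In this section, we prove Proposition 2.4. Let $\mathcal D(v)=\sum_{|x-y|\le1}(v_x-v_y)^2$. If a symmetric matrix $R$ has exponentially decaying entries and $R\mathbf 1=0$, then
$$
|\langle v,Rv\rangle|=\tfrac12\Big|\sum_{x,y}R(x,y)(v_x-v_y)^2\Big|\lesssim\mathcal D(v).\tag{4.1}
$$

### 4.1. A single step

**Lemma 4.1.** *Uniformly in $j$ and $J$, one has $|A_j(x,y)|\lesssim e^{-c|x-y|}$, $\langle v,A_jv\rangle\asymp\mathcal D(v)$, and $A_j+Q^*Q\ge c$.*

*Proof.* Let $j\ge1$ and $M=A+Q_j^*s_j^{-1}Q_j$, so that $A_j=s_j^{-1}-s_j^{-1}Q_jM^{-1}Q_j^*s_j^{-1}$. The Poincaré and trace inequalities on blocks give $M\asymp A+16^{-j}$. They also show that conjugation by $e^\rho$, with $\rho$ an $a4^{-j}$-Lipschitz function, changes the form of $M$ by $O(a)M$. Taking $a$ small proves the decay.

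The bound $\langle v,A_jv\rangle\lesssim\mathcal D(v)$ follows from (4.1). The reverse bound follows from (2.3) and $\mathcal D(Q_ju)\lesssim\langle u,Au\rangle$. Finally, $|v|^2\lesssim\mathcal D(v)+|Qv|^2$. ∎

We now fix $\gamma>0$, and then $\eta_0>0$, so small that $A_j$ decays at rate $4\gamma$ and the following holds. If a matrix $R$ satisfies $|R(x,y)|\le\eta_0e^{-2\gamma|x-y|}$, then for every $\gamma$-Lipschitz $\rho$,
$$
\langle e^\rho v,(A_j+R+Q^*Q)e^{-\rho}v\rangle\ge c|v|^2.\tag{4.2}
$$
We assume $\eta\le\eta_0$ throughout.

Write $W_j=F_j-\bar F_j$, so that
$$
W_j(\phi)=-\frac1p\int_0^p(p-s)S_j(\phi+s\mathbf 1)\,ds.\tag{4.3}
$$
For $\lambda\in[0,1]$, let $\mathbf P^\lambda_\psi$ be the probability measure proportional to $e^{-U}$, where $U=\bar F_j+\lambda W_j+\frac12|\psi-Q\phi|^2$. We omit $\lambda$ when it equals one. To measure the size of a field, we use
$$
[\phi]_x=\sup_y\frac{1+|\phi_y|}{1+|x-y|}.
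$$

**Lemma 4.2.** *Assume $(\mathrm H_j)$. Then $\mathbf P_\psi^\lambda$ is uniformly log-concave, and*
$$
|\operatorname{Cov}(f,g)|\lesssim\sum_{x,y}e^{-\gamma|x-y|}\|\partial_xf\|_2\|\partial_yg\|_2.\tag{4.4}
$$
*If $x$ lies in the block $X$, then $\mathbf E_\psi[\phi]_x^r\lesssim_r[\psi]_X^r$ for all $r\ge1$. All partial derivatives of $S_{j+1}$ of order one, two or three are $O(z_j)$.*

*Proof.* The function $\bar F_j+\lambda W_j$ is a convex combination of shifts of $F_j$, so (4.2) applies to $\operatorname{Hess}U$. Let $\mathcal L_\psi$ be the Langevin generator of the measure, and put $\mathcal A=-\mathcal L_\psi+\operatorname{Hess}U$. The Helffer–Sjöstrand formula [HSj94] states that $\operatorname{Cov}(f,g)=\mathbf E\langle\nabla f,\mathcal A^{-1}\nabla g\rangle$. Since (4.2) also holds for $\mathcal A$, we obtain (4.4).

Let $m=\mathbf E_\psi\phi$. The variables $\phi_x-m_x$ are uniformly sub-Gaussian. Since $\mathbf E_\psi\nabla U=0$, the entries of $\nabla U(m)$ are $O(1)$. So are those of $\nabla F_j(0)=\nabla W_j(0)$. Hence $(A_j+R+Q^*Q)m=Q^*\psi+O(1)$ with $R$ as in (4.2). The inverse of this matrix decays exponentially, which proves the moment bound.

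Shifting the integration variable shows that $S_{j+1}(\psi)=\mathbf E_\psi S_j$. Thus
$$
\partial_XS_{j+1}=\operatorname{Cov}(S_j,(Q\phi)_X).\tag{4.5}
$$
Higher derivatives are covariances of $S_j$ with polynomials in the centred variables $(Q\phi)_X$. All of them are bounded by (4.4). ∎

### 4.2. Locality

Consider two sets of data $(\Lambda,\theta,\phi)$ and $(\Lambda',\theta',\phi')$ at level $j$, where the squares may be translated along the grid of blocks. They *agree up to distance $d$ from $x$* if the squares contain the same blocks within distance $d$ of $x$, and the phases and fields coincide on these blocks. Let $\omega_j(d)$ and $\tau_j(d)$ be the suprema, over all such pairs, of
$$
\frac{|\partial_xF_j(\phi)-\partial_xF_j'(\phi')|}{[\phi]_x+[\phi']_x}\qquad\text{and}\qquad\frac{|\partial_xS_j(\phi)-\partial_xS_j'(\phi')|}{[\phi]_x+[\phi']_x}.
$$
It is essential that the next estimate is linear in $\tilde z_j$.

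**Lemma 4.3.** *Assume $(\mathrm H_i)$ for $i\le j$. Then $\tau_{j+1}(d)\lesssim\tilde z_je^{-cd}$ and $|\partial_x\partial_yS_j|\lesssim\tilde z_je^{-c|x-y|}$.*

*Proof.* Let $i\le j$. Take data at level $i+1$, with fields $\psi,\psi'$, which agree up to a large distance $d$ from $X$. Put $a=[\psi]_X+[\psi']_X$. Let $B_r$ be the ball of radius $r$ at level $i$ around a site of $X$. The squares and phases coincide on $B_{4d}$.

*Step 1: $\omega_i(d)\lesssim e^{-\gamma d}$ for $i\le j$.* Run the Langevin dynamics for $\mathbf P_\psi$ and $\mathbf P'_{\psi'}$ with the same noise at common indices. Let $(\phi,\phi')$ have a stationary joint law. Take a ball $B(x,R)\subset B_{4d}$ with $R\ge6$, and let $v$ be the restriction of $\phi-\phi'$ to it. On this ball,
$$
\dot v=-\big(\nabla U(\phi)-\nabla U(\phi-v)\big)-r,\qquad r=\nabla U(\phi-v)-\nabla U'(\phi').
$$
The fields $\phi-v$ and $\phi'$ coincide on the ball. By Lemma 4.2, $\|r_y\|_2\lesssim ad^C$ on the ball, and $\|r_y\|_2\lesssim ad^C\omega_i(R/2)$ for $|y-x|\le R/2$. Testing against $e^{-2\gamma|\cdot-x|}v$, and using (4.2) and stationarity, gives
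$$
\|\phi_x-\phi'_x\|_2\lesssim ad^C\big(\omega_i(R/2)+e^{-\gamma R/2}\big).\tag{4.6}
$$
Now $\partial_X\mathcal RF_i(\psi)=\psi_X-\mathbf E_\psi(Q\phi)_X$. The subtracted linear term is an average of the same expression over bounded constant fields. Hence
$$
\omega_{i+1}(d)\le Cd^C\big(\omega_i(2d-2)+e^{-2\gamma d}\big).
$$
Since $\omega_0(d)=0$ for $d\ge1$, and $\omega_i\lesssim1$ by $(\mathrm H_i)$, the claim follows by induction.

*Step 2: Exact coupling.* By (4.6), $\|\phi_x-\phi_x'\|_2\lesssim ae^{-cd}$ on $B_{7d/2}$. Consider the two conditional laws on $B_{3d}$, given the respective fields outside. By Step 1, the gradients of their potentials differ by $O(ae^{-cd})$ in $L^2$. Both laws are uniformly log-concave. The log-Sobolev and Pinsker inequalities therefore bound their expected total variation distance by $O(ae^{-cd})$. After resampling in $B_{3d}$, we may assume that
$$
\mathbf P(\phi\ne\phi'\text{ on }B_{3d})\lesssim ae^{-cd}.\tag{4.7}
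$$

*Step 3: The oscillating part.* We compare the two covariances (4.5). We may assume $ae^{-cd}\le1$, because each of them is $O(z_i)$.

Let $m=\mathbf E\phi$, and let $\pi$ replace a field by $m$ on $B_d$. By (4.4), $S_i\circ\pi$ and $S_i'\circ\pi$ contribute $O(z_ie^{-cd})$. The remainder is
$$
G=S_i-S_i\circ\pi=\sum_{y\in B_d}(\phi_y-m_y)\int_0^1\partial_yS_i\big(\pi\phi+t(\phi-\pi\phi)\big)\,dt,
$$
and $G'$ is defined in the same way. On $B_d$, the variables $\phi_y-m_y$ and $\phi_y'-m_y$ have bounded moments, and $|\mathbf E\phi'_y-m_y|\lesssim ae^{-cd}$.

If $\phi=\phi'$ on $B_{3d}$, the integrands in $G$ and $G'$ involve data which agree up to distance $2d$. Otherwise we use $|\partial_yS_i|\le z_i$ and (4.7). The covariances therefore differ by at most
$$
Cd^C\big(a\tau_i(2d)+z_i(ae^{-cd})^{1/2}\big).
$$
After decreasing $c$, we obtain, for all $d\ge1$,
$$
\tau_{i+1}(d)\le Cd^C\tau_i(2d)+Cz_ie^{-cd},\qquad\tau_0=0.
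$$
Upon iteration, the coefficient of $z_{j-k}$ in the bound for $\tau_{j+1}(d)$ is at most $Ce^{Ck^2}d^{Ck}e^{-c2^kd}\lesssim2^{-k}e^{-cd/2}$. This proves the first claim.

For the second claim, Lemma 2.2 allows us to take $\phi=0$. The function $t\mapsto\partial_xS_j(t\delta_y)$ varies by $O(\tilde z_je^{-c|x-y|})$ on $[-1,1]$. Its second derivative is $O(\tilde z_j)$ by Lemma 4.2. Interpolation bounds its first derivative. ∎

### 4.3. The Hessian

**Lemma 4.4.** *For every $\eta\le\eta_0$, there is $\delta_0\in(0,\eta]$ with the following property. If $\sum_{i\le j}z_i^2\le\delta_0^2$, then $(\mathrm H_i)$ and $\operatorname{Hess}\bar F_i\ge\frac12A_i$ hold for $i\le j+1$.*

*Proof.* We show inductively that $(\mathrm H_i)$ holds and that
$$
(1-d_i)A_i\le\operatorname{Hess}\bar F_i\le(1+d_i)A_i,\qquad d_i=C\sum_{k<i}\tilde z_k^2\lesssim\delta_0^2.\tag{4.8}
$$
The case $i=0$ is immediate.

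We have $\operatorname{Hess}\mathcal R\bar F_i=1-Q\operatorname{Cov}^0(\phi)Q^*$. By the Brascamp–Lieb and Cramér–Rao inequalities, $\operatorname{Cov}^0(\phi)$ lies between the two matrices $((1\pm d_i)A_i+Q^*Q)^{-1}$. Since $\langle\psi,A_{i+1}\psi\rangle=\min_\phi(\langle\phi,A_i\phi\rangle+|\psi-Q\phi|^2)$, it follows that $\operatorname{Hess}\mathcal R\bar F_i$ lies between $(1\pm d_i)A_{i+1}$.

Next, consider $E=\overline{\mathcal RF_i}-\mathcal R\bar F_i$. The derivative of $\mathcal R(\bar F_i+\lambda W_i)$ at $\lambda=0$ is $\mathbf E^0_\psi W_i$, whose average over shifts vanishes. By Taylor's formula, $\partial_X\partial_YE$ is therefore bounded by the supremum, over $\lambda$ and $\psi$, of the joint cumulant of $W_i,W_i,(Q\phi)_X,(Q\phi)_Y$ under $\mathbf P^\lambda_\psi$.

Let $m$ be the mean of this measure. Write $W_i(\phi)-W_i(m)=\sum_xf_x$, where
$$
f_x=(\phi_x-m_x)\int_0^1\partial_xW_i(m+t(\phi-m))\,dt .
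$$
By (4.3) and Lemma 4.3, $\|f_x\|_r\lesssim_r\tilde z_i$ and $\|\partial_yf_x\|_r\lesssim_r\tilde z_ie^{-c|x-y|}$.

Four points of diameter $L$ can be split into two groups at distance at least $L/3$. A joint cumulant is a finite sum of terms, each containing a covariance between products from the two groups. By (4.4), the cumulant of $f_x,f_y,(Q\phi)_X,(Q\phi)_Y$ is thus $O(\tilde z_i^2e^{-cL})$. Summing over $x,y$ gives $|\partial_X\partial_YE|\lesssim\tilde z_i^2e^{-c|X-Y|}$. As $E$ is invariant under constant shifts, (4.1) yields (4.8) at level $i+1$.

By (4.8), (4.3) and Lemma 4.2, the entries of $\operatorname{Hess}F_{i+1}-A_{i+1}$ are $O(\delta_0)$. By (4.4), they are also $O(e^{-4\gamma|X-Y|})$, because one block at level $i+1$ is four blocks wide at level $i$. The geometric mean of these bounds gives $(\mathrm H_{i+1})$ if $\delta_0$ is small. ∎

### 4.4. The oscillating part

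We now compare $z_j$ with the quantities in the sum rule. This is where the second component of the block fields is used.

**Lemma 4.5.** *There are integers $k_0,n_0$ such that, if $j\ge1$ and $(\mathrm H_i)$ holds for $i\le j$, then*
$$
z_{j+1}\le\tfrac18\tilde z_j+C\zeta,\qquad\zeta=\max\{\zeta_n(4^i):1\le n\le n_0,\ j+1\le i\le j+1+k_0\}.
$$

*Proof.* By Lemma 2.2, it suffices to bound $\partial_xS_{j+1}(0)$. Let $K=4^{k_0}$. If $\Lambda$ is more than $K$ blocks wide at level $j+1$, replace it by a $K\times K$ sub-square containing all blocks of $\Lambda$ within distance $K/4$ of $x$. By Lemma 4.3, the error is at most $\tilde z_j/16$ once $K$ is a large constant. From now on, we work in this bounded number of blocks.

By Lemma 2.2, $\partial_{\mathbf 1}S_j^\theta\le h:=\partial_{\mathbf 1}S^0_j(0)$. Since $S_j$ is periodic and averages to zero over shifts, $|S_j|\le ph$. Thus (4.5) gives $|\partial_xS_{j+1}|\lesssim h$.

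Let $\hat\rho$ be the characteristic function of $\phi_j$ for $\theta=0$. By Fourier inversion,
$$
h=\frac{\int\langle q,\mathbf 1\rangle^2\hat\rho(q)\,dq}{\int\hat\rho(q)\,dq},
$$
where the integrals are over all charges. For neutral $q$, Lemma 2.1 gives $\hat\rho(q)\ge e^{-C|q|^2}$. In particular, the denominator is $\gtrsim1$.

For non-neutral $q$, we integrate by parts in the direction $\mathbf 1$ at level $j-1$. Since $|S_{j-1}|\lesssim z_{j-1}$, this gives
$$
\hat\rho(q)=e^{-|q|^2/2}\,\mathbb Ee^{i\langle q,Q\phi_{j-1}\rangle}\lesssim z_{j-1}e^{-|q|^2/2}.
$$
Suppose $|q|\le R$ and $\langle q,\mathbf 1\rangle=n\beta>0$. Let $q_0$ be the charge, supported on second components, with $Q_j^*q_0=n\beta q_R$. The function $\hat\rho$ inherits the inequality of Lemma 2.1(a), so
$$
\hat\rho(q)^2\le\frac{\hat\rho(q_0)\hat\rho(2q-q_0)}{\hat\rho(q-q_0)^2}\le C_R\,\zeta\,z_{j-1},
$$
provided $n_0$ is large depending on $R$. Hence $h\le Ce^{-R^2/4}z_{j-1}+C_R(\zeta z_{j-1})^{1/2}$. Take $R$ large and use Young's inequality. ∎

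The next lemma is needed only to show that the rough phase is not empty.

**Lemma 4.6.** *Let $\kappa,\varepsilon'>0$. There are $k>k_0$ and $\eta>0$ such that, if $\beta^2\ge8\pi+\kappa$, $j\ge1$, and $(\mathrm H_i)$ holds for $i\le j$, then $\zeta_n(4^{j+k})\le\varepsilon'\tilde z_j$ for $1\le n\le n_0$.*

*Proof.* Work with $\theta=0$ in a square of $K\times K$ blocks at level $j$, where $K=4^k$. With $q_0$ as above, $\zeta_n\lesssim\hat\rho(q_0)$. Two integrations by parts give
$$
n^2\beta^2\hat\rho(q_0)=\mathbb E\Big[\Big(\sum_x\partial_xS_j-S_j^2\Big)e^{i\langle q_0,\phi_j\rangle}\Big].
$$
By $(\mathrm H_j)$, we have $S_j^2\le C_K\eta z_j$. Since $F_j$ is even, $(\mathrm H_j)$ also shows that, for small $\eta$, the law of $\phi_j$ is within $C_K\eta$ in total variation of its law for $z=0$. Up to an error $C_K\eta z_j$, we may thus drop $S_j^2$ and use the Gaussian law.

Fix $x$ and a small $a>0$, and choose the representative with $\phi_x\in[0,p)$. Set the argument of $\partial_xS_j$ to zero beyond distance $K^a$ from $x$. By Lemma 4.3, this changes the expectation by $O(\tilde z_je^{-cK^a})$. For any field $v$ which vanishes within that distance, Gaussian integration along $v$ bounds the new expectation by
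$$
z_j\exp\Big(-\frac{\langle q_0,v\rangle^2}{2\langle v,A_jv\rangle}\Big).
$$
Take $v=Q_jf$, where $f$ is radial about $x$ and increases logarithmically from $0$ to $1$ between the radii $4K^a$ and $4K^{1-a}$, in units of blocks. Then $\langle q_0,v\rangle=n\beta(1-o(1))$. By (2.3), $\langle v,A_jv\rangle\le(2\pi+o(1))/((1-2a)\log K)$.

For small $a$, the bound is therefore $z_jK^{-2-c}$ with $c=c(\kappa)>0$. Sum over the $2K^2$ indices, choose $K$ large, and then choose $\eta$ small. ∎

*Proof of Proposition 2.4.* Let $Z_j=(\sum_{i\le j}z_i^2)^{1/2}$, and note that $\sum_{i\le j}\tilde z_i^2\le4Z_j^2$. As long as $Z_j\le\delta_0$, Lemma 4.4 supplies the hypotheses of the other lemmas.

If $\sigma\ge\frac12$, Proposition 2.3(1) gives $\sum_i\zeta_n(4^i)^2\lesssim_n1-\sigma$. Lemma 4.5 and $z_1\lesssim z_0$ then yield
$$
Z_{j+1}\le\tfrac14Z_j+Cz+C\sqrt{1-\sigma}.
$$
If instead $\beta^2\ge8\pi+\kappa$, insert Lemma 4.6 with a small $\varepsilon'$ into Lemma 4.5, decreasing $\eta$ if necessary. For the first $k$ steps, use $z_{i+1}\lesssim z_i$. This yields $Z_{j+1}\le\frac12Z_j+C_\kappa z$.

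Under either set of assumptions, induction gives $Z_j\le\delta_0$ for all $j$. ∎

## 5. Mobility and spectral gap

From now on, $\theta=0$ and $(\beta,z)$ is $\eta$-regular with $\eta$ small. The measure $\mathbf P_\psi$ is the conditional law of $\phi_i$ given $\phi_{i+1}=\psi$.

For a vector $w$ at level $i+1$, we call the vector field $y=\mathcal A^{-1}Q^*w$ at level $i$ its *lift*. By the Helffer–Sjöstrand formula,
$$
\langle\nabla_\psi\mathbf E_\psi G,w\rangle=\operatorname{Cov}(G,\langle Q\phi,w\rangle)=\mathbf E_\psi\langle\nabla G,y\rangle .
$$
Starting from a function $w_k$ of $\phi_k$, repeated lifting defines $w_i$ for $i<k$. Writing $G_i=\mathbb E[G(u)\mid\phi_i]$, we obtain
$$
\langle\nabla G_k,w_k\rangle=\mathbb E[\langle\nabla G_j,w_j\rangle\mid\phi_k],\qquad j\le k.\tag{5.1}
$$

Let $v^{(1)}$ denote the first component of a field, with $v^{(1)}=v$ at level $0$. Put $f_i=\operatorname{Hess}F_i\,w_i$, $\eta_j^2=\sum_{i\ge j}z_i^2$, and
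$$
a_i=16^i\,\mathbb E|w_i^{(1)}|^2,\qquad b_i=16^i\,\mathbb E\langle w_i^{(1)},f_i^{(1)}\rangle,\qquad d_i=16^i\,\mathbb E\langle w_i,A_iw_i\rangle .
$$

**Lemma 5.1.** *For $j\le k$, and also conditionally on $\phi_k$,*
$$
a_j\le(1+C\eta_j)a_k+C\big(d_k+\sqrt{a_kd_k}\big),\qquad d_j\lesssim d_k+\eta_j^2a_k.\tag{5.2}
$$
*If $g$ is smooth, $w_k=Q_kg_N$, $K=N/4^k$ and $j\ge1$, then*
$$
16^j\,\mathbb E|w_j-Q_jg_N|^2\lesssim_g(\eta_j+K^{-1})N^2.\tag{5.3}
$$

*Proof.* Consider one step, from $w$ to its lift $y$. Let $f=\operatorname{Hess}F_{i+1}w$, $D=\langle w,A_{i+1}w\rangle$, and $e=D+z_i^2|w^{(1)}|^2$. Note that $|w|^2\lesssim|w^{(1)}|^2+D$.

The matrix $R=\operatorname{Hess}F_i-A_i$ satisfies $R\mathbf 1=\nabla S_i$. Together with $(\mathrm H_i)$, this gives
$$
|Rv|\lesssim\eta\,\mathcal D(v)^{1/2}+z_i|v|.\tag{5.4}
$$
The Gaussian lift $y^0=(A_i+Q^*Q)^{-1}Q^*w$ satisfies $\langle y^0,A_iy^0\rangle+|w-Qy^0|^2=D$, and $y-y^0=-\mathcal A^{-1}Ry^0$. Let $\tilde w$ be the blockwise constant extension of $w$, or of $w^{(1)}$ if $i=0$. By (5.4),
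$$
\mathbf E_\psi\langle y,A_iy\rangle\le4D+Cz_i^2|w^{(1)}|^2,\qquad\mathbf E_\psi|y-\tilde w|^2+\mathbf E_\psi|\operatorname{Hess}F_i\,y|^2\lesssim e .
$$

We also have two exact identities:
$$
\mathbf E_\psi Qy=w-f,\qquad\mathbf E_\psi[\operatorname{Hess}F_i\,y]=Q^*f.\tag{5.5}
$$
The first is the formula $\operatorname{Hess}F_{i+1}=1-Q\operatorname{Cov}(\phi)Q^*$. The second follows by averaging $\mathcal Ay=Q^*w$.

Expand around $\tilde w$, and evaluate the linear terms using (5.5). With $e_i=d_{i+1}+z_i^2a_{i+1}$, we get
$$
d_i\le\tfrac14d_{i+1}+Cz_i^2a_{i+1},\qquad a_i=a_{i+1}-2b_{i+1}+O(e_i),\qquad b_i=\tfrac1{16}b_{i+1}+O(e_i),
$$
the last relation for $i\ge1$. Let $a_*=\max_{j\le i\le k}a_i$. Summing the first and third relations gives
$$
\sum_{i=j}^kd_i+\sum_{i=j}^{k-1}e_i\lesssim d_k+\eta_j^2a_*,\qquad\sum_{i=j+1}^k|b_i|\lesssim|b_k|+d_k+\eta_j^2a_*.
$$
By (5.4), $|b_k|\lesssim\sqrt{a_kd_k}+\eta_ja_k$. Summing the second relation now proves (5.2).

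For (5.3), let $\tilde w$ be the blockwise constant extension of $w_k$ to level $j$. Iterating (5.5), and using that $QQ^*=\frac1{16}$ on first components, we find
$$
16^j\,\mathbb E|w_j^{(1)}-\tilde w^{(1)}|^2=a_j-a_k+O(|b_k|).
$$
The difference between the two components of $w_j$ is controlled by $d_j$. Since $a_k\lesssim N^2$, $d_k\lesssim N^2/K^2$, and $\tilde w-Q_jg_N=O(1/K)$ pointwise, (5.3) follows. ∎

*Proof of Proposition 2.5.* Let $\rho$ be the density of $\phi_J$, let $\bar\rho$ be its average over shifts, and take $w_J=(\bar\rho/\rho)\mathbf 1$. Level $J$ consists of a single block, so $\bar\rho/\rho=1+O(\eta)$. Also $d_J=0$. By (5.2), $\mathbb E|w_0|^2\le(1+C\eta)N^2$.

Apply (5.1) to $G=\sum_xu_x-G_*$. Since $G_J(\phi+p\mathbf 1)=G_J(\phi)+pN^2$,
$$
N^2=\int\bar\rho\,\partial_{\mathbf 1}G_J=\mathbb E\langle\mathbf 1-\nabla G_*,w_0\rangle\le N^2\sqrt{\mu_N(1+C\eta)}.
$$
This is the bound on $\mu_N$.

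Now let $G$ be periodic. Taking $w_k=\nabla G_k$ in (5.1) and (5.2) gives the first inequality in
$$
\mathbb E|\nabla G_k|^2\lesssim16^k\nu|\nabla G|^2,\qquad\mathbb E(G-G_k)^2\lesssim16^k\nu|\nabla G|^2.\tag{5.6}
$$
The second follows by summing the Poincaré inequalities $\mathbb E\operatorname{Var}(G_i\mid\phi_{i+1})\lesssim\mathbb E|\nabla G_i|^2$ over $i<k$.

The law of $\phi_J$ is a bounded perturbation of the product of a uniform measure on a circle and a uniformly log-concave measure on $\mathbb R$. It therefore satisfies a uniform Poincaré inequality. Hence $\operatorname{Var}G\lesssim N^2\nu|\nabla G|^2$.

For the upper bound on the gap, let $q$ be $\ell$ minus its mean. Proposition 2.3(3) gives $\operatorname{gap}_N\le(\mu_N|q|^2)^{-1}\lesssim N^{-2}$. ∎

## 6. The scaling limit

In this section, we prove Proposition 2.6. We need an ergodic theorem at small scales and a Gaussian approximation at large scales.

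**Lemma 6.1.** *As $\Lambda$ increases to $\mathbb Z^2$, the measures $\nu$ converge locally to a translation-invariant measure $\nu_\infty$. For all $O,O'\in L^2(\nu_\infty)$ which are even under $u\mapsto-u$, the covariance of $O$ with the translate of $O'$ by $x$ tends to zero as $|x|\to\infty$.*

*Proof.* By Lemma 2.1(b), $\hat\nu(q)$ increases with the square. Together with Gaussian domination, this gives convergence, uniformly in the distance to the boundary.

On a fixed square $\Lambda_0$, consider
$$
\Psi=\exp\Big(\tfrac12\langle u,Tu\rangle-\sum_yt_y\cos\beta u_y\Big),\qquad0\le T\le\tfrac14A_{\Lambda_0},\quad0\le t_y\le z .
$$
Gaussian domination bounds $\Psi$ in $L^3$. Reweighting $\nu$ by a translate of $\Psi$ weakens the couplings, but leaves them unchanged on any square disjoint from the translate of $\Lambda_0$. By Lemma 2.1(b), the reweighted expectation of $\cos\langle q,u\rangle$ lies between its value in such a square and $\hat\nu_\infty(q)$. This proves the claim for $O=\cos\langle q,u\rangle$ and $O'=\Psi$.

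The cosines span a dense subspace of the even functions. Differentiating in $T$ and $t$ shows that the closed span of the functions $\Psi$ contains all polynomials in the variables $\cos\beta u_y$ and in products of two gradients. These variables have exponential moments, and almost surely they determine $u$ modulo $p\mathbf 1$ up to sign. So the functions $\Psi$ also span a dense subspace. ∎

Below, $g=g^m_N$ for a fixed $m$. Then $Ag=\lambda_Ng$, with $N^2\lambda_N\to\pi^2|m|^2$.

**Lemma 6.2.** *With $4^k=N/K$,*
$$
\lim_{K\to\infty}\limsup_{N\to\infty}\mathbb E\Big[\big(\langle Q_kg,\nabla F_k(\phi_k)\rangle-\sigma^{-1}\langle Ag,u\rangle\big)^2\Big]=0 .
$$

*Proof.* Fix $K$ and pass to a subsequence. By Gaussian domination, we may assume that the variables $\langle Ah_N,u\rangle$ converge jointly in law to a linear process $U(h)$, which extends to $h\in H^1([0,1]^2)$. Averages over blocks and their faces are continuous on $H^1$, so $U$ also describes the limit of $Q_ku$ modulo constants.

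Let $\Gamma(h)=\log\mathbb Ee^{U(h)}$ and $v(h)=\operatorname{Var}U(h)$. By Lemma 2.1(c), $\Gamma-\frac12v$ is convex and non-negative. By Proposition 2.3(4), $\Gamma(h)\le\frac\sigma2\|\nabla h\|^2$. For $h=x_1$, we have $v(h)=\sigma$.

Thus $\Gamma-\frac12v$ vanishes on the line $\mathbb Rx_1$, and by convexity it is invariant under translations along this line. Also, $x_1$ is in the kernel of the non-negative form $\sigma\|\nabla h\|^2-v(h)$. It follows that $U(x_1)$ is Gaussian with variance $\sigma$, and independent of the variables $U(h)$ with $\int\partial_{x_1}h=0$.

Let $Qh$ now denote the block and face averages of $h$ on the $K\times K$ grid in $[0,1]^2$. Modulo constants, the limit of $\phi_k$ is $U(x_1)Qx_1$ plus an independent vector. Its Fisher information in the direction $Qx_1$ is therefore at most $1/\sigma$. The same holds for $x_2$.

The functions $F_k$ have bounded Hessians and uniform quadratic growth modulo constants, and $z_k\to0$. Along a further subsequence, after normalization, they converge in $C^1_{\rm loc}$ to a shift-invariant function. Hence $\mathbb E[\nabla F_k\otimes\nabla F_k]=\mathbb E\operatorname{Hess}F_k$ converges to the Fisher information matrix $M_K$ of the limit.

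The matrix $M_K$ decays exponentially and annihilates $\mathbf 1$. Taylor expansion in (4.1) gives, for smooth $h$,
$$
\langle Qh,M_KQh\rangle=\int\nabla h\cdot a_K\nabla h+O_h(1/K),
$$
where the $a_K$ are uniformly bounded fields of symmetric matrices. Let $a$ be a weak-$*$ limit point as $K\to\infty$. We have shown that $\int\operatorname{tr}a\le2/\sigma$.

Let $h$ be smooth with vanishing normal derivative. Let $q$ be the neutral charge whose first components are the integrals of $-\Delta h$ over the blocks. Put $Z=\langle Q_kh_N,\nabla F_k(\phi_k)\rangle$ and $Z'=\langle q,\phi_k\rangle$. As $N\to\infty$ and then $K\to\infty$:

- $\mathbb E[ZZ']=\langle q,Q_kh_N\rangle\to\|\nabla h\|^2$, by integration by parts;
- $Z'-\langle Ah_N,u\rangle\to0$ in $L^2$, by Gaussian domination;
- $\limsup\mathbb E[Z'^2]\le\sigma\|\nabla h\|^2$, by the bound on $v$.

Along the chosen subsequences, we conclude that
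$$
0\le\limsup\mathbb E\big[(Z-Z'/\sigma)^2\big]\le\int\nabla h\cdot(a-\sigma^{-1})\nabla h.\tag{6.1}
$$
Rapidly oscillating $h$ with compact support show that $a\ge\sigma^{-1}$ almost everywhere. The bound on the trace then forces $a=\sigma^{-1}$. Taking $h=g^m$ in (6.1) finishes the proof. ∎

*Proof of Proposition 2.6.* We use martingale approximation with correctors, in the spirit of [KV86]. Let $P_T$ be the semigroup of (SG), and put
$$
G^T=P_T\langle g,u\rangle,\qquad w^T=\nabla P_T\sum_xu_x .
$$

*Step 1: Correctors.* By reversibility, $\|G^T-\langle g,u\rangle\|_2^2\le2T|g|^2$. Moreover, $\partial_T\|\nabla G^T\|_2^2=-2\|\mathcal LG^T\|_2^2$, and $\|\mathcal LG^T\|_2$ is non-increasing. Hence
$$
\|\mathcal LG^T\|_2^2\le N^2/(2T).\tag{6.2}
$$

The Jacobian of the flow of (SG) lies entrywise between $0$ and $e^{z\beta^2T}e^{-TA}$. Therefore $w_x^T=O_T(1)$ and
$$
\partial_xG^T=g_xw_x^T+O_T(1/N).\tag{6.3}
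$$
The drift is Lipschitz and of finite range. So, away from the boundary, $w_x^T$ is approximated in $L^2$, uniformly in $N$, by bounded continuous local functions. It thus defines an even stationary field under $\nu_\infty$.

Let $\mu(T)=\nu_\infty(w_0^T)\ge0$. The operator $-\mathcal L+\operatorname{Hess}H$ is symmetric and $w^T=e^{-T(-\mathcal L+\operatorname{Hess}H)}\mathbf 1$. Consequently,
$$
\nu_\infty(w_0^Tw_0^S)=\mu(T+S).
$$
The function $\mu(T)$ is non-increasing, and we call its limit $\mu$. The last identity shows that $w_0^T$ converges in $L^2(\nu_\infty)$ to an even variable with mean $\mu$. By Lemma 6.1 and (6.3),
$$
\lim_{j\to\infty}\limsup_{T\to\infty}\limsup_{N\to\infty}16^jN^{-2}\,\nu|Q_j\nabla G^T-\mu Q_jg|^2=0.\tag{6.4}
$$

*Step 2: Replacement of the drift.* Let $G$ be periodic with $\|G\|_2\le1$ and $\|\nabla G\|_2\le1/N$. Below, $o(1)$ is uniform in $G$, and the limits are taken in the order $N\to\infty$, $T\to\infty$, and $j,K\to\infty$. We have
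$$
\begin{aligned}
-\nu(G\,\mathcal LG^T)&=\mathbb E\langle\nabla G_j,Q_j\nabla G^T\rangle+O(4^jT^{-1/2})\\
&=\mu\,\mathbb E\langle\nabla G_j,Q_jg\rangle+o(1)\\
&=\mu\,\mathbb E\langle\nabla G_k,Q_kg\rangle+o(1)\\
&=\mu\sigma^{-1}\nu(G\langle Ag,u\rangle)+o(1).
\end{aligned}\tag{6.5}
$$
In the first line, we replaced $G$ by $G_j(\phi_j)$ using (5.6) and (6.2), and integrated by parts in $u$. The second line uses (5.6) and (6.4). The third uses (5.1) and (5.3). The last uses integration by parts in $\phi_k$ and Lemma 6.2.

Thus $\Phi=\mathcal LG^T+\mu\sigma^{-1}\langle Ag,u\rangle$ satisfies $\nu(\Phi\,(1-N^2\mathcal L)^{-1}\Phi)\to0$ as $N\to\infty$ and then $T\to\infty$. By the spectral theorem,
$$
\int_0^t\Phi(u(N^2s))\,ds\to0\quad\text{in }L^2,
$$
locally uniformly in $t$.

*Step 3: Identification of $\mu$.* By (2.1), $\limsup_N\mu_N\le\mu(2T)$ for every $T$. Hence $\limsup_N\mu_N\le\mu$, and $\mu>0$ by Proposition 2.5.

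Conversely, $\|\nabla G_*\|_2\le N$, and the gap estimate gives $\|G_*\|_2\lesssim N^2$. So (6.5) applies to $G=cG_*/N^2$ and $g=\mathbf 1$, and gives $\nu\langle\nabla G_*,w^T\rangle=o(N^2)$. Therefore
$$
\mu(T)+o(1)=N^{-2}\nu\langle\mathbf 1-\nabla G_*,w^T\rangle\le\sqrt{\mu_N\,\mu(2T)}+o(1).
$$
This shows that $\mu_N\to\mu$.

*Step 4: Convergence.* Itô's formula for $N^{-2}G^T(u(N^2t))$, together with Steps 1 and 2, gives
$$
Y_t^N(m)-Y_0^N(m)+\frac\mu\sigma\pi^2|m|^2\int_0^tY_s^N(m)\,ds=M_t^{N,T}(m)+o(1)
$$
in $L^2$, locally uniformly in $t$. Here $M^{N,T}(m)$ is a continuous martingale. By (6.3), Lemma 6.1 and stationarity, the bracket of $M^{N,T}(m)$ and $M^{N,T}(m')$ converges in $L^1$ to $2\mu(2T)\,t\int g^mg^{m'}$. By the martingale central limit theorem, these martingales converge jointly to Brownian motions with this covariance.

Letting $T\to\infty$ settles the zero mode. For $m\ne0$, extend the stationary process to negative times and solve the linear equation from time $-R$. By Gaussian domination, the initial value contributes $O(e^{-cR})$ in $L^2$. Letting $N$, $T$ and $R$ tend to infinity, in this order, gives joint convergence to the solution of (1.1). ∎
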